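\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\aav}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{On the number and nesting of the nodal domains of Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The random wave model predicts that the Eisenstein series $E(z,\frac12+it)$ has about $t^2$ nodal domains in any fixed disc of the modular surface. We show that the number is $t^{2-o(1)}$ for $t$ outside a set of density zero. The same holds for the closed nodal curves that enclose any prescribed nesting pattern.
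\end{abstract}

\maketitle

\section{Introduction}

For $z=x+iy$ in the upper half plane and a cusp $p=-d/c\in\Q\cup\{\infty\}$, with $c,d$ coprime, put $q_p(z)=|cz+d|^2/y$. The Eisenstein series of $SL_2(\Z)$ is the meromorphic continuation of $E(z,s)=\sum_p q_p(z)^{-s}$. For $t>0$ and $s=\frac12+it$, the function
\[
f_t(z)=\pi^{-s}\Gamma(s)\zeta(2s)E(z,s)
\]
is a nonzero multiple of $E(z,s)$. It is real valued and satisfies $y^2\Delta f_t+(\frac14+t^2)f_t=0$, where $\Delta$ is the Euclidean Laplacian.

Let $D$ be a disc whose closure lies in the interior of the standard fundamental domain, and let $N(t,D)$ be the number of nodal domains of $f_t$ contained in $D$. The Faber--Krahn inequality gives $N(t,D)\ll t^2$. Suppose that a closed curve $\gamma\subset D$ is a component of $f_t^{-1}(0)$ and that $f_t$ has no singular zero on or inside $\gamma$. The nodal domains inside $\gamma$ then form a rooted tree: two domains are joined if they are adjacent, and the root is the domain adjacent to $\gamma$. For a finite rooted tree $\tau$, let $N_\tau(t,D)$ count the curves $\gamma$ whose tree is $\tau$.

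For random monochromatic waves these counts are well understood. The number of nodal domains has order $t^2$ by Nazarov and Sodin \cite{NS}. Every tree occurs with positive frequency by Sarnak and Wigman \cite{SW}, and in higher dimensions so does every admissible diffeomorphism type by Canzani and Sarnak \cite{CS}. Since the geodesic flow on the modular surface is chaotic, its eigenfunctions are expected to behave in the same way \cite{HR,BS}.

Much less is known for the eigenfunctions themselves. Ghosh, Reznikov and Sarnak \cite{GRS1} call a nodal domain \emph{inert} if it is preserved by $z\mapsto-\bar z$, and \emph{split} otherwise. They produce inert domains from sign changes on the fixed curve of this reflection, both for cusp forms and for Eisenstein series. Along these lines Jang and Jung \cite{JJ} proved unconditionally that the nodal count of Hecke--Maass forms grows, and Zenz \cite{Ze} obtained $t^{1/6-\ep}$ domains meeting a fixed segment for even cusp forms. For Eisenstein series, Kelmer, Kontorovich and Lutsko \cite{KKL} obtained $t^{1-\ep}$ sign changes for a set of $t$ of density one. This method cannot give more than $O(t)$ domains in a compact set. The split domains should be the vast majority, and the problem of producing any of them is raised in \cite[\S1]{GRS1} and again in \cite[Remark 1.5]{GRS2}. We solve it for Eisenstein series, with the predicted exponent.

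\begin{theorem}\label{T: main}
There is a set $\mathcal T\subset(1,\infty)$ of density one with the following property. For every disc $D$ as above, every finite rooted tree $\tau$ and every $\ep>0$,
\[
t^{2-\ep}\le N_\tau(t,D)\le N(t,D)\ll t^2
\]
for all sufficiently large $t\in\mathcal T$.
\end{theorem}

If $D$ misses the imaginary axis, all of these domains are split. The theorem determines the exponent only. We do not obtain the asymptotic law of \cite{BS}, and the proof does not apply to cusp forms.

As in \cite{CS}, the idea is to start from a solution of
\begin{equation}\label{E: helm}
\Delta u+u=0\qquad\text{on }\R^2
\end{equation}
whose zero set has the required shape, to approximate it by plane waves, and to use the stability of regular zero sets. Here the approximation has to be carried out by $f_t$ itself. We write $B_R$ for the closed disc of radius $R$ about the origin of $\R^2=\mathbb C$.

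\begin{theorem}\label{T: local}
Let $u\not\equiv0$ be a real solution of \eqref{E: helm} and let $R,\theta,\ep>0$. There is $y_0>0$ such that, for all $t$ outside a set of density zero, one can find $\lambda>0$ and at least $t^{2-\ep}$ points $z$ for which the discs $z+(y_0/t)B_R$ are disjoint, lie in $D$, and
\[
\big\|\lambda f_t(z+y_0X/t)-u(X)\big\|_{C^1(B_R)}<\theta .
\]
\end{theorem}

Theorem \ref{T: local} implies Theorem \ref{T: main}. Indeed, by \cite[Theorem 1.1]{SW}, for each $\tau$ there is a solution $u$ of \eqref{E: helm} with a closed nodal curve whose tree is $\tau$, and with no singular zero on or inside that curve. Take $R$ so that the curve lies in the interior of $B_R$. By Thom's isotopy theorem \cite[Theorem 20.2]{AR}, every function sufficiently close to $u$ in $C^1(B_R)$ has such a curve as well. It is enough to consider countably many triples $(D,\tau,\ep)$, and countably many sets of density one contain a common set of density one, each up to a bounded set.

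To prove Theorem \ref{T: local}, we view $f_t$ at the scale of a wavelength as a sum of plane waves, one for each cusp. Its typical size is $\sqrt{\log t}$, and every dyadic range of $q_p$ up to $t$ contributes equally to the variance. We build a weight that aligns the waves coming from cusps of small height, so that they add up to a large multiple of $\sqrt{\log t}\;u$. We then show that the weight leaves the size of everything else unchanged. The needed independence of phases holds near a point of $\Q(i)$, where it reduces to a count of linear relations among rational points on the unit circle.

\section{Proof of Theorem \ref{T: local}}

By \cite{CS}, real linear combinations of $\cos(\xi\cdot X)$ and $\sin(\xi\cdot X)$, with $|\xi|=1$, approximate every solution of \eqref{E: helm} in $C^1(B_R)$. We may move each $\xi$ into the open upper half of the circle, by a change of sign and a small perturbation, and then replace it by a small bump. After rescaling $u$ and $\theta$ we may therefore assume that
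\begin{equation}\label{E: target}
u=\Re h,\qquad h(X)=\int_{S^1}\varphi(\xi)e^{i\xi\cdot X}\,d\xi,\qquad \int_{S^1}|\varphi|^2\,d\xi=1 .
\end{equation}
Here $d\xi$ is the uniform probability measure, and $\varphi$ is continuous with compact support in the open upper half circle.

Fix $z_0=x_0+iy_0\in D\cap\Q(i)$. Let $k$ be a large integer and set
\[
L=\sum_{j\le k}\frac1j,\qquad \eta=L^{-3/2},\qquad \nu=\eta L=L^{-1/2},\qquad \rho=T^{-20\nu}.
\]
We assume $\nu\le1/200$, and we let $T\to\infty$ with $k$ fixed. Throughout,
\[
|z-z_0|\le\rho,\qquad T/2\le t\le3T,\qquad X\in B_{R+1},\qquad z_X=z+y_0X/t .
\]
Implied constants may depend on $k$, but constants denoted by $C$ do not. A quantity is \emph{negligible} if it is $O(T^{-N})$ for every $N$.

Put $b_p=-\log q_p(\cdot)$. Its derivatives of positive order are bounded near $z_0$, uniformly in $p$. From now on $q_p$ without an argument means $q_p(z_0)$. Let $w_p$ be a primitive Gaussian integer (one with coprime real and imaginary parts) that is a real multiple of $cz_0+d$, and put $U_p=w_p/\overline{w_p}$. Then $|w_p|^2\asymp q_p$, and differentiation gives
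\begin{equation}\label{E: derivs}
\xi_p:=y_0\nabla b_p(z_0)=iU_p,\qquad \partial_{\bar z}^2b_p(z_0)=\frac{2U_p-U_p^2}{4y_0^2}.
\end{equation}
For $p\neq p'$ we have
\begin{equation}\label{E: sep}
|\xi_p-\xi_{p'}|=\frac{2|cd'-c'd|}{\sqrt{q_pq_{p'}}}\ge\frac2{\sqrt{q_pq_{p'}}}.
\end{equation}
The numbers $(cz_0+d)/\sqrt{y_0}$ are the primitive vectors of a unimodular lattice. Counting them in sectors gives, for continuous $\phi$ and $0\le a<b$,
\begin{equation}\label{E: equi}
\sum_{T^a<q_p\le T^b}\frac{\phi(\xi_p)}{q_p}=\Big(\frac3\pi(b-a)\int_{S^1}\phi\,d\xi+o(1)\Big)\log T .
\end{equation}

We first split the rescaled function $F(X)=f_t(z_X)/(2|\pi^{-s}\Gamma(s)|)$ into a short sum and a long sum.

\begin{proposition}\label{P: afe}
With $\vartheta_t=\arg(\pi^{-s}\Gamma(s))$ we have, uniformly in $z$, $t$ and $X$,
\[
F=\Re\Big(e^{i\vartheta_t}\big(\zeta(1+2it)\,Y+G\big)\Big)+o(1),
\]
where
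\[
Y=\sum_{q_p\le T^{2\nu}}\frac{e^{itb_p(z)}e^{i\xi_p\cdot X}}{\sqrt{q_p}},\qquad
G=\sum_{\substack{q_p>T^{2\nu},\ m\ge1\\ m^2q_p\le T/\rho}}m^{-2it}e^{itb_p(z)}A_{p,m}(z,t,X).
\]
The amplitudes satisfy $|A_{p,m}|\le C/(m\sqrt{q_p})$. All their derivatives with respect to $x$, $y$ and $\log t$ are $O(1/(m\sqrt{q_p}))$.
\end{proposition}

\begin{proof}
The function $\pi^{-s}\Gamma(s)\zeta(2s)E(z,s)$ is invariant under $s\mapsto1-s$, and its only poles are at $0$ and $1$. The usual contour shift \cite[\S5.2]{IK} gives
\[
F=\Re\Big(e^{i\vartheta_t}\sum_p\sum_{m\ge1}\big(m^2q_p(z_X)\big)^{-s}\,V_t\big(m^2q_p(z_X)\big)\Big)+O(e^{-t}),
\]
where
\[
V_t(q)=\frac1{2\pi i}\int_{(2)}(\pi q)^{-\alpha}\,\frac{\Gamma(s+\alpha)}{\Gamma(s)}\,e^{\alpha^2}\,\frac{d\alpha}\alpha .
\]
Move the contour to $\Re\alpha=N$ if $q\ge t$, and to $\Re\alpha=-\frac14$ otherwise. Stirling's formula shows that $V_t(q)$ and all its derivatives in $\log q$ and $\log t$ are $O((1+q/t)^{-N})$. Hence the terms with $m^2q_p>T/\rho$ are negligible. Next,
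\[
t\big(b_p(z_X)-b_p(z)\big)=\int_0^1y_0X\cdot\nabla b_p(z+ry_0X/t)\,dr=\xi_p\cdot X+O(\rho),
\]
and the integral has bounded derivatives in $x$, $y$ and $\log t$. So the terms with $q_p>T^{2\nu}$ have the form stated for $G$.

For the remaining cusps we sum over $m$ under the integral, which produces the factor $\zeta(2s+2\alpha)$, and move to $\Re\alpha=-\frac14$. The pole at $\alpha=-it$ contributes negligibly. Weyl's bound $\zeta(\frac12+it)\ll t^{1/6+o(1)}$ \cite[Ch.~V]{Ti} then gives
\[
\sum_{m\ge1}m^{-2s}V_t(m^2q)=\zeta(1+2it)+O\big(q^{1/4}T^{-1/13}\big).
\]
We also have $q_p(z_X)=q_p(1+O(\rho))$, $\zeta(1+2it)\ll\log T$ and $\sum_{q_p\le Q}q_p^{-1/2}\ll\sqrt Q$. These cusps therefore contribute $\zeta(1+2it)Y$, with an error $O\big(T^{\nu}(\rho\log T+T^{\nu/2-1/13})\big)=o(1)$.
\end{proof}

We now define the weight. For $1\le j\le k$ let
\[
\mathcal P_j=\big\{p:\ T^{\eta/(j+1)}<q_p\le T^{\eta/j}\big\},\qquad \beta_j^2=\sum_{p\in\mathcal P_j}\frac{|\varphi(\xi_p)|^2}{q_p}\sim\frac{3\eta\log T}{\pi j(j+1)} ,
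\]
and set
\[
S_j=\frac1{\beta_j}\sum_{p\in\mathcal P_j}\frac{\overline{\varphi(\xi_p)}}{\sqrt{q_p}}\,e^{itb_p(z)},\qquad W=\prod_{j=1}^k|1+S_j|^2 .
\]
We shall see that under this weight $Y$ stays close to
\[
\mathcal M(X)=\sum_{j=1}^k\frac1{2\beta_j}\sum_{p\in\mathcal P_j}\frac{\varphi(\xi_p)}{q_p}\,e^{i\xi_p\cdot X}.
\]
By \eqref{E: equi}, uniformly for $X\in B_{R+1}$,
\begin{equation}\label{E: mean}
\mathcal M=\big(A\,h+o(1)\big)\sqrt{\log T},\qquad A=\frac12\sqrt{\frac{3\eta}\pi}\,\sum_{j\le k}\frac1{\sqrt{j(j+1)}}\ge\frac{L^{1/4}}{4}.
\end{equation}
The point of the choice of the $\mathcal P_j$ is that, as $k\to\infty$, the amplitude $A$ tends to infinity while the exponent $\nu$ tends to zero.

Expand $W$ and $W|Y-\mathcal M|^2$ as sums of terms
\[
a\,e^{it\Theta(z)},\qquad \Theta=\sum_{l=1}^n\sigma_lb_{p_l},\qquad \sigma_l=\pm1,\quad n\le2k+2 .
\]
Each coefficient satisfies $|a|\ll T^{o(1)}\prod_l|w_{p_l}|^{-1}$. Since $\sum_j\eta/j=\nu$, we have
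\begin{align}
\prod_l|w_{p_l}|&\ll T^{\nu},&\sum|a|&\ll T^{\nu}&&\text{for }W,\label{E: size1}\\
\prod_l|w_{p_l}|&\ll T^{3\nu},&\sum|a|&\ll T^{3\nu+o(1)}&&\text{for }W|Y-\mathcal M|^2.\label{E: size2}
\end{align}
Call a term \emph{diagonal} if each cusp occurs in it equally often with each sign. By \eqref{E: derivs}, a term is stationary at $z_0$ exactly when $\sum\sigma_lU_{p_l}=0$. The next proposition shows that this is rare off the diagonal.

\begin{proposition}\label{P: relations}
Fix $n\ge2$ and signs $\sigma_1,\dots,\sigma_n$, and let $1\le Q\le T$. Consider the tuples of primitive Gaussian integers $w_1,\dots,w_n$ of modulus at most $T$, with $|w_1|\ge Q$, for which the numbers $U_l=w_l/\overline{w_l}$ satisfy the following conditions:
\begin{itemize}
\item[(a)] $\sum\sigma_lU_l=0$;
\item[(b)] no $l$ has both $\sigma_l=-\sigma_1$ and $U_l=U_1$;
\item[(c)] either $U_l\ne-U_1$ for all $l$, or $\sum\sigma_lU_l^2=0$.
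\end{itemize}
The sum of $|w_1\cdots w_n|^{-1}$ over these tuples is at most $Q^{-1/n}T^{o(1)}$.
\end{proposition}

\begin{proof}
Let $\varpi\nmid2$ be a Gaussian prime dividing some $w_l$. By primitivity $\overline\varpi\nmid w_l$, so $U_l$ has a pole at $\overline\varpi$ whose order is the exponent of $\varpi$ in $w_l$. By (a), the largest of these exponents is attained at least twice. Hence $\varpi^2\mid w_1\cdots w_n$ for every such $\varpi$, and $w_1\mid(1+i)w_2\cdots w_n$. In particular, for some $l\ge2$ the divisor $g=\gcd(w_1,w_l)$ has $|g|\gg Q^{1/n}$. By symmetry in the notation we take $l=2$.

Write $w_1=gv_1$, $w_2=gv_2$ and $P=v_1v_2w_3\cdots w_n$. A prime dividing $P$ exactly once must divide $(1+i)g$. Thus $P=er$, with $r$ squarefull and $|e|\le2|g|$.

We claim that $v_1,v_2,w_3,\dots,w_n$ determine $g$ up to $O(1)$ choices. Put $U=g/\overline g$ and $V_l=v_l/\overline{v_l}$. Condition (a) reads
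\[
U\,(\sigma_1V_1+\sigma_2V_2)=-\sum_{l\ge3}\sigma_lU_l .
\]
This determines $U$ unless the bracket vanishes. If it vanishes, (b) forces $\sigma_2=\sigma_1$ and $U_2=-U_1$. Then (c) gives $2\sigma_1U^2V_1^2=-\sum_{l\ge3}\sigma_lU_l^2$, which determines $U$ up to sign. Since $g$ is primitive, $U$ determines it up to sign, and the claim follows.

Each $P$ has $T^{o(1)}$ factorizations into $n$ factors. So the tuples with $M\le|g|<2M$ contribute at most
\[
T^{o(1)}M^{-2}\sum_{0<|e|\le4M}\frac1{|e|}\sum_{\substack{r\text{ squarefull}\\ 0<|r|\le T^n}}\frac1{|r|}\le T^{o(1)}M^{-1}.
\]
Here the sum over $r$ is $O(\log T)$, because $r$ is a square times a cube up to a unit. Summing over dyadic $M\gg Q^{1/n}$ completes the proof.
\end{proof}

\begin{corollary}\label{C: flat}
There is $\delta=\delta(k)>0$ such that $\sum|a|\ll T^{-\delta}$ for each of the following sets of terms:
\begin{itemize}
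\item[(i)] the non-diagonal terms of $W$ with $\sum\sigma_lU_{p_l}=0$;
\item[(ii)] the non-diagonal terms of $W|Y-\mathcal M|^2$ with $\sum\sigma_lU_{p_l}=\sum\sigma_lU_{p_l}^2=0$.
\end{itemize}
\end{corollary}

\begin{proof}
Remove pairs of equal cusps with opposite signs until none is left. Summing over a removed pair costs a factor $O(\log T)$. What remains is a nonempty tuple satisfying (a), and satisfying (b) for any choice of first entry.

This tuple contains a cusp with $q_p>T^{\eta/(k+1)}$. Otherwise it would come from $Y$ and $\overline Y$ alone, so $\Theta$ would be $\pm b_p$ or $b_p-b_{p'}$ with $p\neq p'$, and (a) would fail. Put that cusp first. In case (i) all the $\xi_{p_l}$ lie in an open half circle, so the first alternative in (c) holds. In case (ii) the second one holds. Now apply Proposition \ref{P: relations} with $Q\asymp T^{\eta/(2k+2)}$.
\end{proof}

Fix a smooth $\chi\ge0$ supported in the unit disc, with integral one. Fix also a smooth $\psi\ge0$ supported in $[\frac12,3]$ and equal to $1$ on $[1,2]$. We use the averages
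\[
\av{\Phi}=\frac1{\rho^2}\int\Phi\;\chi\Big(\frac{z-z_0}\rho\Big)\,dx\,dy,\qquad
\aav{\Phi}=\frac1T\int\av{\Phi}\,\psi\Big(\frac tT\Big)\,dt .
\]
For the short sum no average over $t$ is needed.

\begin{proposition}\label{P: short}
For $T$ large, uniformly in $t$ and $X$,
\[
\av{W}=2^k+o(1)\qquad\text{and}\qquad\av{W|Y-\mathcal M|^2}\le C\,2^k\log T .
\]
\end{proposition}

\begin{proof}
We first show that the non-diagonal terms contribute $o(1)$.

Suppose $\sum\sigma_lU_{p_l}\ne0$. Clearing denominators and using \eqref{E: size2}, we see that this sum is $\gg T^{-3\nu}$ in modulus. Since $\rho=T^{-20\nu}$, we get $|\nabla\Theta|\gg T^{-3\nu}$ on the whole disc. Repeated integration by parts shows that $\av{e^{it\Theta}}$ is negligible.

Suppose $\sum\sigma_lU_{p_l}=0$ but $\sum\sigma_lU_{p_l}^2\ne0$. Then $|\partial_{\bar z}^2\Theta(z_0)|\gg T^{-6\nu}$ by \eqref{E: derivs}. So the second derivative of $\Theta$ in some fixed direction is $\gg T^{-6\nu}$ in modulus on the whole disc. Van der Corput's lemma along that direction gives
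\[
\av{e^{it\Theta}}\ll(T^{1-6\nu}\rho^2)^{-1/2}=T^{-1/2+23\nu}.
\]
By \eqref{E: size2} these terms contribute $O(T^{-1/2+26\nu+o(1)})=o(1)$. The other non-diagonal terms are covered by Corollary \ref{C: flat}.

The sum of the diagonal terms is the expectation obtained when the $e^{itb_p}$ are replaced by independent uniform points of the circle. In that model $\mathbb E|1+S_j|^2=2$, so $\mathbb EW=2^k$. Write $Y=Y_0+Y_1+\dots+Y_k$, where $Y_j$ for $j\ge1$ collects the cusps in $\mathcal P_j$. Under the probability measure with density $2^{-k}W$ the $Y_j$ are independent, and $Y_0$ keeps its original law. For $j\ge1$, invariance under a common rotation of the phases shows that the mean of $Y_j$ is $\frac12\mathbb E[\overline{S_j}Y_j]$. Hence the mean of $Y$ is $\mathcal M$. The second moment of $Y_j$ is
\[
\tfrac12\big(\mathbb E|Y_j|^2+\mathbb E|S_jY_j|^2\big)\le\tfrac32\,\mathbb E|Y_j|^2 .
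\]
So the variance of $Y$ is at most $\frac32\sum_{q_p\le T^{2\nu}}q_p^{-1}\le C\log T$.
\end{proof}

\begin{proposition}\label{P: long}
For $T$ large, uniformly in $X$, we have $\aav{W|G|^2}\le C\,2^k\log T$.
\end{proposition}

\begin{proof}
For a set $\mathcal A$ of cusps let $G_{\mathcal A}$ be the corresponding part of $G$. We begin by showing that, up to a negligible error,
\begin{equation}\label{E: orth}
\aav{|G_{\mathcal A}|^2}\le C\sum_{\substack{p\in\mathcal A\\ T^{2\nu}<q_p\le T/\rho}}\frac1{q_p}.
\end{equation}
The right side bounds the contribution of the pairs $(p,m)=(p',m')$. For two distinct indices the phase is $t\Phi$, where $\Phi=b_p-b_{p'}-2\log(m/m')$. Put $\omega=|\xi_p-\xi_{p'}|$. From
\[
\partial_z\Phi=\frac{c'd-cd'}{(cz+d)(c'z+d')}
\]
we see that $|\nabla\Phi|\asymp\omega$ and that all higher derivatives are $O(\omega)$. If $\omega\ge T^{-3/4}$, each integration by parts in $z$ gains a factor $(T\rho\,\omega)^{-1}\le T^{-1/10}$, so the pair is negligible.

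Suppose instead that $\omega<T^{-3/4}$. The vectors $m(cz_0+d)$ and $m'(c'z_0+d')$ belong to a fixed lattice, are distinct up to sign, and have length $O((T/\rho)^{1/2})$. The lines they span make an angle $O(T^{-3/4})$. So the logarithms of their lengths differ by $\gg(\rho/T)^{1/2}\ge T^{-0.55}$. Thus $|\Phi(z_0)|\gg T^{-0.55}$, and the same holds on the whole disc. Integration by parts in $t$ shows that this pair is negligible too. There are only polynomially many pairs, so \eqref{E: orth} follows.

In particular $\aav{|G|^2}\le C\log T$. Now expand $W$. Its diagonal terms add up to $2^k$, and so they contribute at most $C2^k\log T$. By Corollary \ref{C: flat}(i), the non-diagonal terms with $\nabla\Theta(z_0)=0$ contribute $O(T^{-\delta}\log T)$. For each remaining term the vector $v=y_0\nabla\Theta(z_0)$ satisfies $T^{-\nu}\ll|v|\ll1$, by \eqref{E: size1}. Since $\sum|a|\ll T^\nu$, it suffices to prove that for such terms
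\begin{equation}\label{E: twist}
\aav{e^{it\Theta}|G|^2}\ll T^{-2\nu}\log T .
\end{equation}

Cut the circle into equal arcs $I$ of length about $\rho^{1/2}$, with centres $\xi_I$. Let $G_I$ be the part of $G$ with $\xi_p\in I$. For $\xi_p\in I$ and $\xi_{p'}\in I'$ we have, on the disc,
\[
y_0\nabla(\Theta+b_p-b_{p'})=v+\xi_I-\xi_{I'}+O(\rho^{1/2}).
\]
Integrating by parts in $z$, we find that $\aav{e^{it\Theta}G_I\overline{G_{I'}}}$ is negligible unless $|v+\xi_I-\xi_{I'}|\ll\rho^{1/2}$. Each arc belongs to $O(1)$ pairs of this kind. By Cauchy--Schwarz and \eqref{E: orth}, the left side of \eqref{E: twist} is therefore, up to a negligible error, at most a constant times the sum of $1/q_p$ over the cusps with $T^{2\nu}<q_p\le T/\rho$ and
\[
\big|\,|v|^2\pm2\,\xi_p\cdot v\,\big|\ll\rho^{1/2}
\]
for one of the two signs. This condition confines $\xi_p$ to at most four arcs of length
\[
\ell\ll(\rho^{1/2}/|v|)^{1/2}\ll T^{-4\nu}.
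\]
By \eqref{E: sep}, such an arc contains $O(1+\ell Q)$ of the $\xi_p$ with $q_p\le Q$. Summing over dyadic $Q$ gives $O(T^{-2\nu}+\ell\log T)$, which proves \eqref{E: twist}.
\end{proof}

We need one more fact, namely that $\zeta(1+2it)$ is rarely small:
\begin{equation}\label{E: zeta}
\int_T^{2T}|\zeta(1+2it)|^{-2}\,dt\le CT .
\end{equation}
This is classical. By the zero-free region \cite[Ch.~III]{Ti}, $1/\zeta(1+2it)$ differs by $o(1)$ from $\sum_{n\le N}\mu(n)n^{-1-2it}$ when $\log N=(\log T)^{20}$. The mean value theorem of \cite{MV} bounds the integral of the square of this sum by a constant times $\sum_{n\le N}(T+n)n^{-2}\ll T$.

\subsection{Completion of the proof}

Let $J$ be a large integer, to be chosen before $k$. For each $J$-th root of unity $\omega$, apply the construction above with $\overline\omega\varphi$ in place of $\varphi$. This gives weights $W_\omega$, and means $\mathcal M_\omega=(A\,\overline\omega h+o(1))\sqrt{\log T}$ by \eqref{E: mean}. The sums $Y$ and $G$ do not depend on $\omega$. Write $\|\cdot\|$ for the norm of $L^2(B_{R+1})$ in the variable $X$.

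Call $t\in[T,2T]$ \emph{good} if
\[
|\zeta(1+2it)|\ge A^{-1/4}\qquad\text{and}\qquad\av{W_\omega\|G\|^2}\le2^kA^{1/2}\log T\quad\text{for all }\omega .
\]
By \eqref{E: zeta}, Proposition \ref{P: long} and Markov's inequality, the $t$ that are not good have measure at most $CJA^{-1/2}T$.

Fix a good $t$, and choose $\omega$ within $\pi/J$ of $e^{i\vartheta_t}\zeta(1+2it)/|\zeta(1+2it)|$. Put
\[
\widetilde F=\frac{F}{|\zeta(1+2it)|\,A\sqrt{\log T}} .
\]
This is $f_t(z_X)$ times a positive number that does not depend on $z$ or $X$. By Proposition \ref{P: afe} and \eqref{E: target},
\[
\|\widetilde F-u\|\le\frac CJ+\frac{\|Y-\mathcal M_\omega\|+A^{1/4}\|G\|}{A\sqrt{\log T}}+o(1).
\]
By Proposition \ref{P: short} and the definition of a good $t$, the middle term has mean square at most $C/A$ with respect to the probability measure $\Phi\mapsto\av{W_\omega\Phi}/\av{W_\omega}$. So it is at most $CA^{-1/2}$ on a set $\mathcal Z$ of points $z$ that carries at least half of this measure. Since $W_\omega\ll T^\nu$ by \eqref{E: size1}, we get
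\[
\operatorname{area}(\mathcal Z)\gg\rho^2T^{-\nu}=T^{-41\nu}.
\]

The eigenvalue equation for $f_t$ reads $\Delta\widetilde F+(1+O(\rho))\widetilde F=0$ in the variable $X$, while $u$ satisfies \eqref{E: helm}. Interior elliptic estimates then give, for $z\in\mathcal Z$,
\[
\|\widetilde F-u\|_{C^1(B_R)}\le C\big(J^{-1}+A^{-1/2}\big)+o(1).
\]
Choose $J$, and then $k$, so large that the right side is less than $\theta$ for large $T$, and that $41\nu<\ep$. A maximal $(3Ry_0/t)$-separated subset of $\mathcal Z$ has $\gg T^{2-41\nu}$ points, which is at least $t^{2-\ep}$ for $T$ large. The discs $z+(y_0/t)B_R$ centred at these points are disjoint and lie in $D$.

So the conclusion of Theorem \ref{T: local} holds for every good $t$ once $T$ is large. That conclusion does not involve $k$, and the proportion $CJA^{-1/2}$ of excluded $t$ tends to zero as $k\to\infty$. Hence the set of $t$ for which it fails has density zero. \qed

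\begin{remark}
The loss of $t^{\ep}$ comes from the bound used for $W$ and, more seriously, from working in the shrinking disc $|z-z_0|\le\rho$. In that disc the arithmetic of $z_0$ controls how close a phase can come to being stationary. To reach the order $t^2$ by this method one would need similar control at a typical point of $D$.
\end{remark}

We close by recording where the ingredients come from. The passage from a solution of \eqref{E: helm} to prescribed nodal components is that of \cite{CS}, which builds on Enciso and Peralta-Salas \cite{EP}. Statements of the type of Theorem \ref{T: local} are known as inverse localization; on spheres and tori they are proved using large eigenspaces \cite{EPT}. Treating the phases of a deterministic eigenfunction as independent, by averaging over the base point, goes back to Bourgain's work on the torus \cite{Bo}. Ingremeau \cite{In} obtained nodal counts of order $t^2$ from sums of plane waves on certain surfaces of infinite area. The weight $W$ is a resonator in the sense of Soundararajan \cite{So}, and the gain from spreading it over many scales is in the spirit of Bondarenko and Seip \cite{BoS}. The use of squarefull numbers in Proposition \ref{P: relations} follows Karatsuba's count of relations among reciprocals of integers \cite{Ka}.

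\end{document}
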